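# Invisible motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we construct, for every prime $p$, non-zero $p$-primary torsion Chow motives over $\mathbb C$ which have no motivic cohomology over any algebraically closed field. In particular, they have no Chow groups, higher Chow groups or singular cohomology. For $p=2$ they are direct summands of threefolds, and no smaller dimension is possible. These motives come in a family whose members with algebraically independent parameters generate independent tensor ideals. So torsion motives of $p$-level one already generate $2^{2^{\aleph_0}}$ different tensor ideals.

## 1 Introduction

The aim of this paper is to show that a Chow motive can be non-zero although it carries no algebraic cycles and no cohomology.

With rational coefficients this does not happen. By an argument of Bloch, a complex Chow motive without Chow groups is zero [Bl, Ja]. So the question concerns *torsion motives*, those whose identity map has finite order. The first examples were found by Gorchinskiy and Orlov [GO], and their systematic study was begun by Vishik [Vi1]. He expects them to generate the kernel of the isotropic realisations, and so they are the objects for which other means of detection are needed. He introduced the *$p$-level*, the analogue of the type of a finite spectrum. He also described the $p$-torsion motives of surfaces, starting from their étale cohomology.

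This leaves two basic questions. Are torsion motives always detected by cohomology, or by cycles? Does the level classify the tensor ideals they generate, as the type does in the theorem of Hopkins and Smith [HS]? We show that both answers are negative, at every prime.

Call a torsion motive *invisible* if all its motivic homology and cohomology groups vanish over every algebraically closed field. For each prime $p$ and each $t\in\mathbb C^\times$ we construct an invisible $p$-primary motive $P_t$ (Theorems 3.2 and 3.7). It is a summand in the motive of a $(p+1)$-dimensional variety, birational to a Severi–Brauer bundle over a rational surface. It is non-zero if $t$ is transcendental, or if $t$ is a prime number not dividing $6p$ (Corollary 4.4). For $p=2$ the complement of $P_t$ is a sum of Tate motives. This gives a unirational threefold which has the same higher Chow groups as a sum of Tate motives, but whose motive is not such a sum (Corollary 4.5).

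These motives $P_t$ have $p$-level one. Nevertheless, for algebraically independent parameters, the tensor ideals generated by them and by their products satisfy only the obvious inclusions (Theorem 4.6). It also follows that the torsion motives without cohomology cannot be generated by fewer than $2^{\aleph_0}$ objects.

The closest earlier result is due to Ottem [Ot]. He found rationally connected threefolds with a cohomological decomposition of the diagonal but no Chow-theoretic one. Our threefolds have the same property, and the priority for this phenomenon is his. The new points here are the vanishing of all motivic cohomology, the construction at odd primes, and the results on tensor ideals.

The main work is at odd primes. We start with the generic symbol $(a,b)$ on a two-dimensional torus and pass to a double cover which splits along each side of the toric boundary, but not along the whole boundary. The anti-invariant part of the motive of the open Severi–Brauer bundle is then pure, because a circle has no cohomology with coefficients in the sign local system once $2$ is inverted. Its motivic cohomology is that of a Tate motive, by a theorem of Merkurjev and Suslin [MS2].

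To see that the motive is not Tate, we let $t$ tend to zero. In the limit the sign disappears and a Brauer class of Artin–Mumford type [AM, CO] appears. This step uses the specialisation method of Voisin [Vo2] and Colliot-Thélène–Pirutka [CP], in the form given to it by Schreieder [Sch]. We adapt it to detect tensor ideals.

We do not settle Vishik's expectation about the kernel of the isotropic realisations. Nor do we decide whether his Krull–Schmidt theorem for torsion motives of surfaces extends to higher dimension.

## 2 Acyclic and invisible motives

Throughout the paper $k$ is an algebraically closed subfield of $\mathbb C$, and we identify $\mu_n$ with $\mathbb Z/n$. Motives are covariant, and $\{n\}$ stands for $(n)[2n]$. We write $H^{i,j}(M,\mathbb Z)=\operatorname{Hom}(M,\mathbb Z(j)[i])$. We use freely the norm residue theorem and the Beilinson–Lichtenbaum theorem [Voe]. The latter says that $H^{i,j}(M,\mathbb Z/n)\to H^i_{et}(M,\mathbb Z/n)$ is bijective for $i\le j$ and injective for $i=j+1$, if $M$ is a summand in the motive of a smooth variety.

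**Definition 2.1.** *A torsion motive $M$ over $k$ is* acyclic *if $H^*_{et}(M,\mathbb Z/n)=0$ for all $n$. It is* invisible *if all motivic homology and cohomology groups of $M_\Omega$ vanish, for every algebraically closed field $\Omega\supset k$.*

Invisible motives are acyclic. Acyclic motives form a tensor ideal, stable under duality.

**Proposition 2.2.** *Let $M=(X,\rho)$ be acyclic, with $X$ connected.*

1. *For any field $F\supset k$, we have $H^{i,j}(M_F,\mathbb Z)=0$ for $i\le j+2$.*
2. *If $\dim X\le2$, then $M=0$.*
3. *If $\dim X=3$, then $M$ is invisible, and $\operatorname{End}(M)$ embeds into $\operatorname{CH}_0(M_{k(X)})$.*

*Proof.* (1) Let $n$ kill $M$. By the Hochschild–Serre spectral sequence, $M_F$ has no étale cohomology with $\mathbb Z/n$-coefficients. Hence $H^{i-1,j}(M_F,\mathbb Z/n)=0$ for $i\le j+2$. This group surjects onto $H^{i,j}(M_F,\mathbb Z)$.

(2) Apply (1) to $M^\vee=(X,\rho^t)$. We get $\operatorname{CH}^j(M^\vee_F)=0$ for $j\le2$ and all $F$. The group $\operatorname{Hom}(M(X),M)$ has a filtration whose pieces are quotients of sums of groups $\operatorname{CH}^{\dim X-c}(M^\vee_{k(x)})$, where $x\in X$ has codimension $c$. This proves (2), and also the second claim of (3).

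(3) By (1) and the dimension bound, only the groups $H^{j+3,j}(M_\Omega,\mathbb Z)$ with $j\ge3$ can be non-zero. For $j>3$ the group $H^{j+3,j}(X_\Omega,\mathbb Z)$ is a quotient of a sum of copies of $K^M_{j-3}(\Omega)$, so it is divisible. For $j=3$ it is the sum of $\mathbb Z$ and a divisible group. Such groups have no non-zero direct summands of finite exponent. For homology, apply the same argument to $M^\vee$. $\square$

## 3 A family of invisible motives

In this section we fix a prime $p$ and an element $t\in k^\times$.

### 3.1 The base surface

In the rational function field $k(a,u)$ put
$$
\lambda=\frac{(a+t)^2}{6a(a+1)^2},\qquad h=\frac a{a+1},\qquad u'=\frac\lambda u,\qquad b=h\,(1-u)(1-u').\tag{1}
$$
The factor $6$ will matter only in Lemma 4.2. Let $\iota$ be the involution which fixes $a$ and exchanges $u$ and $u'$. Its fixed field is $k(a,b)$. The element $w=u-u'$ satisfies
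$$
w^2=g:=(1+\lambda-b/h)^2-4\lambda .
$$
Let $T=\mathbb G_m^2\subset\overline T=\mathbb P^1\times\mathbb P^1$ have coordinates $(a,b)$. The boundary of $T$ is a square, with four sides and four corners. Let $\alpha=(a,b)\in\operatorname{Br}(T)$ be the class of the symbol algebra of degree $p$.

**Lemma 3.1.** *There is a sequence of blow-ups $B\to\overline T$, with centres not lying over the corners, with the following properties. Let $D\subset B$ be the strict transform of the square, and let $f:S\to B$ be the normalisation of $B$ in $k(a,u)$.*

1. *The surface $S$ is smooth, and $f$ is étale along $D$.*
2. *The curve $D'=f^{-1}(D)$ is a connected cycle of eight rational curves, each mapping isomorphically onto a side of $D$.*
3. *The class $\alpha$ is unramified on $V=B\setminus D$.*
4. *If $p$ is odd, the intersection form is non-degenerate modulo $p$ on the anti-invariant part of the free abelian group on the components of $D'$.*

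*Proof.* The functions $g$, $g/b^2$, $a^2g/b^2$ and $a^2g$ are units at the corners $(\infty,0)$, $(\infty,\infty)$, $(0,\infty)$ and $(0,0)$, respectively. So the double cover is étale near the corners. It splits over each side, with the following sections:
$$
\begin{array}{c|c|c|c}
b=0&a=\infty&b=\infty&a=0\\ \hline
w=1-\lambda&w=1-b&w/b=-1/h&aw=t^2/6-b
\end{array}
$$
Consecutive sections agree at the first three corners. At $(0,0)$ the last section gives $aw=t^2/6$, while the first gives $aw=-t^2/6$. Thus the cover has non-trivial monodromy around the square.

Blow up until the union of $D$ and $\operatorname{div}(g)$ has normal crossings and the components of odd multiplicity in $\operatorname{div}(g)$ are disjoint. Such a component cannot meet $D$, since the cover splits over every side. This gives (1) and (2).

At any point of $\overline T$ other than a corner, one of $a,b$ is a unit. So $\alpha$ splits in an étale neighbourhood of that point. This gives (3).

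The Gram matrix in (4) has size $4$, and its diagonal entries are $2D_i^2$, where $D_i$ are the sides. Its determinant has degree at most one in each $D_i^2$, and the coefficient of $\prod D_i^2$ is $16$. So it defines a non-zero function on $\mathbb F_p^4$. Blowing up general points of the sides, we can give the numbers $D_i^2$ any residues modulo $p$, without affecting (1)–(3). $\square$

The surface $S$ is rational, and $\alpha$ is ramified on it exactly along $D'$. On each component of $D'$ the residue is the class of a coordinate having its zero and pole at the two nodes.

### 3.2 The prime two

Let $p=2$. By Sarkisov [Sa, §5], the class $\alpha$ is represented by a standard conic bundle $X\to S$ with discriminant $D'$. This means that $X$ is a smooth projective threefold of relative Picard number one. The fibres are smooth conics outside $D'$, pairs of lines over the smooth points of $D'$, and double lines over the nodes.

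**Theorem 3.2.** *We have*
$$
M(X)=\mathbb Z\oplus\mathbb Z\{1\}^{\oplus m}\oplus\mathbb Z\{2\}^{\oplus m}\oplus\mathbb Z\{3\}\oplus P_t ,
$$
*where $m=b_2(X)$, the motive $P_t$ is invisible, and $2\cdot\mathrm{id}_{P_t}=0$.*

*Proof.* After adjoining $\sqrt a$, the field $k(X)$ becomes rational. So $X$ has a unirational parametrisation of degree two. In particular it is simply connected, and $H^2(X,\mathbb Z)=\operatorname{Pic}(X)$.

The smooth locus of $D'$ has Euler characteristic zero, so $\chi(X)=2\chi(S)$. Together with $b_2(X)=b_2(S)+1$, this gives $b_3(X)=0$.

Next we show that $\operatorname{Br}(X)=0$. As the generic fibre is a conic, any class in $\operatorname{Br}(X)$ comes from some $\gamma\in\operatorname{Br}(k(S))$. Then $\gamma$ is unramified outside $D'$. On each component of $D'$ its residue is either zero or the residue of $\alpha$. The latter is ramified at both nodes, so reciprocity at the nodes forces the same alternative on adjacent components. Since $D'$ is connected, one of $\gamma$, $\gamma-\alpha$ lies in $\operatorname{Br}(S)=0$.

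Hence $H^3(X,\mathbb Z)=0$, and $H^*(X,\mathbb Z)$ is torsion-free. The group $H^4(X,\mathbb Z)$ is generated by classes of curves, by Voisin's theorem on uniruled threefolds [Vo1]. Dual bases of algebraic classes split off the stated Tate motives, and the complement $P_t$ has no cohomology.

By Bloch–Srinivas [BS], the rational Chow groups of $X_{\mathbb C}$ inject into cohomology, since $\operatorname{CH}_0(X_{\mathbb C})=\mathbb Z$ and $b_3(X)=0$. So $P_t$ has no rational Chow groups over $\mathbb C$, and it is a torsion motive [Bl, Ja].

Now Proposition 2.2(3) applies. It shows that $P_t$ is invisible, and that $\operatorname{End}(P_t)$ embeds into the group of zero-cycles of degree zero on $X_{k(X)}$. This group is killed by the degree of a unirational parametrisation. $\square$

### 3.3 Odd primes

Let $p$ be odd and $\Lambda=\mathbb Z_{(p)}$. We work with $\Lambda$-linear motives over $k$-varieties and their six operations [CD]. A constructible motive vanishes if its restrictions to all points of the scheme vanish. We write $R\Gamma$ and $R\Gamma_c$ for the two push-forwards to $\operatorname{Spec}k$. A superscript $-$ denotes the summand on which $\iota$ acts as $-1$.

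We first compare the motive of a Severi–Brauer scheme with its own Tate twist. The object $\mathcal K$ below plays the role of the reduced Rost motive.

**Lemma 3.3.** *Let $\pi:Y\to W$ be the Severi–Brauer scheme of an Azumaya algebra of degree $p$ over a smooth variety, and let $\mathcal R=\pi_*\mathbf 1$. There are distinguished triangles*
$$
\mathbf 1\to\mathcal R\to\mathcal A,\qquad
\mathcal B\to\mathcal R\{-1\}\to\mathbf 1\{-p\},\qquad
\mathcal A\to\mathcal B\to\mathcal K,\tag{2}
$$
*where $\mathcal K$ is dualisable and vanishes at every point at which the algebra splits. Up to isomorphism, $\mathcal K$ is compatible with restriction to open subsets.*

*Proof.* The first two triangles are defined by the unit and the trace.

The line bundle $\mathcal O(1,-1)$ exists on $Y\times_WY$, because the two Brauer obstructions cancel. Let $\xi$ be its first Chern class. The relative correspondence $\xi^{p-2}$ gives a map $\mathcal R\to\mathcal R\{-1\}$. The groups
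$$
\operatorname{Hom}(\mathbf 1,\mathcal R\{-1\}[*]),\qquad
\operatorname{Hom}(\mathcal R,\mathbf 1\{-p\}[*]),\qquad
\operatorname{Hom}(\mathbf 1,\mathbf 1\{-p\}[*])
$$
are motivic cohomology groups of negative weight, so they vanish. Hence our map factors through a unique map $\mathcal A\to\mathcal B$. Let $\mathcal K$ be its cone.

At a point where the algebra splits, $\mathcal R$ has the basis $1,H,\dots,H^{p-1}$, where $H$ is the hyperplane class. For $1\le i\le p-1$, the correspondence $(H_1-H_2)^{p-2}$ sends $H^i$ to $\pm\binom{p-2}{i-1}H^{i-1}$. These coefficients are units in $\Lambda$, so $\mathcal A\to\mathcal B$ is an isomorphism at this point. $\square$

Let $\mathcal R_T$ and $\mathcal K_T$ be the objects attached to the symbol algebra on $T$. Let $j:T\to\overline T$ be the inclusion and $i$ the inclusion of the square, which we identify with $D$. The next statement is a case of the well-known contraction principle.

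**Lemma 3.4.** *Let $C\subset\overline T$ be the affine toric chart of a corner or of a side. Then the restriction map*
$$
R\Gamma(T,\mathcal K_T)\longrightarrow R\Gamma(C\cap D,\,i^*j_*\mathcal K_T)
$$
*is an isomorphism.*

*Proof.* We must show that $R\Gamma(C,j_!\mathcal F)=0$ for $\mathcal F=\mathcal K_T$. By (2) it is enough to treat $\mathcal F=\mathbf 1$ and $\mathcal F=\mathcal R_T$.

Choose a cocharacter divisible by $p$ in the relative interior of the cone of $C$. Its action extends to a map $\mu:\mathbb A^1\times C\to C$ with $\mu^{-1}(T)=\mathbb G_m\times T$. The action multiplies $a$ and $b$ by $p$-th powers, so it preserves the symbol algebra up to isomorphism. Therefore $\mu^*j_!\mathcal F\cong e_!\mathbf 1\boxtimes j_!\mathcal F$, where $e:\mathbb G_m\to\mathbb A^1$ is the inclusion.

The push-forward of this object to $C$ is zero by homotopy invariance. Since $\mu$ is the identity on $\{1\}\times C$, the identity map of $R\Gamma(C,j_!\mathcal F)$ factors through zero. $\square$

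Now we return to Lemma 3.1. The symbol algebra is defined on the complement of the exceptional curves in $V$. Since $\alpha$ is unramified on the regular surface $V$, it extends to an Azumaya algebra of degree $p$ on $V$: one takes a maximal order [AG]. Let $Y\to V$ be its Severi–Brauer scheme, and let $\mathcal R,\mathcal A,\mathcal B,\mathcal K$ be the objects of Lemma 3.3.

Put $U=S\setminus D'$ and $X^\circ=Y\times_VU$. Let $X$ be any smooth projective compactification of $X^\circ$. It has dimension $d=p+1$. Set
$$
N=M(X^\circ)^-,\qquad \Gamma(\mathcal F)=R\Gamma(U,f^*\mathcal F)^-
$$
for a motive $\mathcal F$ over $V$. Thus $\Gamma(\mathcal R)$ is the dual $N^*$ of $N$.

**Proposition 3.5.** *The motive $N$ is a direct summand of $M(X)$, and $N\cong N^*\{d\}$. The motive $\Gamma(\mathbf 1)$ is a sum of copies of $\Lambda\{-1\}$.*

*Proof.* We use the letters $i$ and $j$ also for the inclusions of $D$ and $V$ in $B$. Let $\partial(\mathcal F)$ be the cone of $R\Gamma_c(U,f^*\mathcal F)^-\to\Gamma(\mathcal F)$. As $f$ is étale along $D$,
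$$
\partial(\mathcal F)=R\Gamma(D,\ i^*j_*\mathcal F\otimes\varepsilon).
$$
Here $\varepsilon$ is the sign local system of $D'\to D$. It is trivial in the chart of each corner and has monodromy $-1$ around the square. We show that $\partial$ vanishes on $\mathbf 1$, on $\mathcal K$ and on $\mathcal R$.

*The object $\mathbf 1$.* The dual graph of $D'$ has no anti-invariant homology, so $M(D')^-=\Lambda\{1\}^{\oplus4}$. The composition
$$
M(D')^-\to M(S)^-\to (M(D')^-)^*\{2\}
$$
is the intersection matrix, which is invertible by Lemma 3.1(4). The cone of the first arrow is $M^c(U)^-$ and the fibre of the second is $M(U)^-$. So both are identified with the complement of $M(D')^-$ in $M(S)^-$. Hence $\partial(\mathbf 1)=0$. Since $S$ is rational, this also proves the claim about $\Gamma(\mathbf 1)$.

*The object $\mathcal K$.* The objects $i^*j_*\mathcal K$ and $i^*j_*\mathcal K_T$ agree outside the finite set $\Sigma$ of points of the square which were blown up. Both vanish at $\Sigma$. Indeed, $\alpha$ splits over an étale neighbourhood in $\overline T$ of a point of $\Sigma$, so $\mathcal K$ and $\mathcal K_T$ vanish over this neighbourhood. Thus the two objects are isomorphic.

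Cover $D$ by the charts of the four corners. By Lemma 3.4 and Mayer–Vietoris, $\partial(\mathcal K)$ is the fibre of an endomorphism of $R\Gamma(T,\mathcal K_T)^{\oplus4}$. This endomorphism is the incidence matrix of the square twisted by $\varepsilon$, whose determinant is $\pm2$. Hence $\partial(\mathcal K)=0$.

*The object $\mathcal R$.* The triangles (2) now give $\partial(\mathcal R)\cong\partial(\mathcal R)\{-1\}$. For a geometric motive $M$ we have $\operatorname{Hom}(M,M\{-n\})=0$ for large $n$. So $\partial(\mathcal R)=0$.

This means that $M(X^\circ)^-\to M^c(X^\circ)^-$ is an isomorphism. It factors through $M(X)$, and its target is $N^*\{d\}$. $\square$

**Lemma 3.6.** *We have $\operatorname{Hom}(\Lambda,\Gamma(\mathcal K)(j)[i])=0$ for all $i,j$.*

*Proof.* By Tsen's theorem, $\alpha$ splits at every non-generic point of $U$. So $f^*\mathcal K$ vanishes on all curves in $U$. As it is dualisable, purity shows that its cohomology does not change when $U$ is shrunk. Thus our group is the anti-invariant part of $\operatorname{Hom}(\Lambda,\mathcal K_F(j)[i])$, where $F=k(S)$.

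Let $\mathcal X$ be the motive of the Čech simplicial scheme of $Y_F$, and let $\widetilde{\mathcal X}$ be the cone of $\mathcal X\to\Lambda$. Since $\mathcal K$ vanishes over all powers of $Y_F$, there are no non-zero maps from $\mathcal X$ to $\mathcal K_F(j)[i]$. Since $\widetilde{\mathcal X}\otimes M(Y_F)=0$, there are none from $\widetilde{\mathcal X}$ to $\mathcal R_F(j)[i]$. By (2), it is therefore enough to show that $\iota$ acts trivially on $H^{*,*}(\widetilde{\mathcal X},\Lambda)$.

We use the theorem of Merkurjev and Suslin [MS2, Theorem 1.15]. It states that this cohomology is generated, as a $K^M_*(F)$-module, by classes obtained from the canonical class $\delta\in H^{3,1}(\mathcal X,\Lambda)$ of the symbol by Milnor operations and products. Moreover, $K^M_*(F)$ acts through its quotient by the norms from closed points of $Y_F$.

The field $F$ has cohomological dimension two, so every element of $F^\times$ is a reduced norm [MS1, Theorem 12.2]. Hence this quotient vanishes in degree one, and so in all positive degrees. The cohomology is therefore generated as a group by the classes just listed. They are defined over $k(a,b)$, so $\iota$ fixes them. $\square$

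**Theorem 3.7.** *We have $N=\mathcal T\oplus P_t$, where $\mathcal T$ is a sum of motives $\Lambda\{m\}$ with $m>0$, and $P_t$ is an invisible $p$-primary torsion motive.*

*Proof.* Let $k_M$ be the cone of $\tau:\mathbb Z/p(-1)\to\mathbb Z/p$, and put
$$
h^{i,j}(\mathcal F)=\operatorname{Hom}(\Lambda,\ \Gamma(\mathcal F)\otimes k_M(j)[i]).
$$
By Lemma 3.6, $h^{*,*}(\mathcal K)=0$. Since $k$ is algebraically closed, Proposition 3.5 gives $h^{i,j}(\mathbf 1)=0$ for $(i,j)\ne(2,1)$. So, for $i<2j$, the triangles (2) give
$$
h^{i,j}(\mathcal R)\hookrightarrow h^{i,j}(\mathcal A)\cong h^{i,j}(\mathcal B)\hookrightarrow h^{i-2,j-1}(\mathcal R).
$$
Iterating, we reach a negative weight. Hence $h^{i,j}(\mathcal R)=0$ for $i<2j$.

Consider the exact sequence
$$
h^{i-1,j}(\mathcal R)\to H^{i,j-1}(N,\mathbb Z/p)\xrightarrow{\ \tau\ }H^{i,j}(N,\mathbb Z/p)\to h^{i,j}(\mathcal R).
$$
As $N$ is a Chow motive, $H^{i,j}(N,\mathbb Z/p)=0$ for $i>2j$. So $\tau$ is always injective, and it is bijective for $i<2j$. By the Beilinson–Lichtenbaum theorem,
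$$
H^{i,j}(N,\mathbb Z/p)\hookrightarrow H^i_{et}(N,\mathbb Z/p)
\qquad\text{and}\qquad
\operatorname{CH}^*(N)/p\ \cong\ H^*_{et}(N,\mathbb Z/p).\tag{3}
$$
By (3) and the self-duality of $N$, the composition pairing between $\operatorname{Hom}(\Lambda\{m\},N)/p$ and $\operatorname{Hom}(N,\Lambda\{m\})/p$ is perfect. Lifting dual bases, we split off a sum $\mathcal T$ of Tate motives which carries all of $H^*_{et}(N,\mathbb Z/p)$. Let $P_t$ be the complement.

With rational coefficients, the powers of the relative canonical class give $\mathcal R\cong\bigoplus_{i=0}^{p-1}\mathbf 1\{-i\}$. So $N_{\mathbb Q}$ is a sum of motives $\mathbb Q\{m\}$ with $1\le m\le p$. This gives the claim about $\mathcal T$. It also shows that $(P_t)_{\mathbb Q}=0$, since $P_t$ has no cohomology. The projector of $P_t$ is thus a $p$-primary torsion cycle, and so it defines an integral torsion motive.

The proof of (3) applies over any algebraically closed $\Omega\supset k$. Hence $(P_t)_\Omega$ has no motivic cohomology modulo $p$. Being killed by a power of $p$, it has no integral motivic cohomology either. For homology, apply the same argument to the summand $P_t^*\{d\}$ of $N$. $\square$

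## 4 Tensor ideals of invisible motives

In this section $p$ is arbitrary, and all motives are considered over $\mathbb C$. The construction of $P_t$ involved some choices, which we make over $\overline{\mathbb Q(t)}$. The results below hold for any such choices.

Write $X_t$ for the variety $X$ of Section 3, and $\eta$ for its generic point. Define a zero-cycle on $X_t$ over $\mathbb C(X_t)$ by
$$
z_t=\begin{cases}[\eta]-[x]&\text{for }p=2,\text{ where }x\in X_t(\mathbb C),\\ [\eta]-[\iota\eta]&\text{for }p\text{ odd.}\end{cases}
$$
By Theorems 3.2 and 3.7, the corresponding map $\mathbb Z_{(p)}\to M(X_t)$ factors through $P_t$. Indeed, there are no non-zero maps from $\mathbb Z_{(p)}$ to $\mathbb Z_{(p)}\{m\}$ for $m>0$.

### 4.1 The fibre at $t=0$

Let $\kappa$ be an algebraically closed field in which $6p\ne0$. Consider the formulas (1) over $\kappa$ with $t=0$, so that
$$
uu'=\lambda_0(a)=\frac a{6(a+1)^2}.
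$$
Let $V_0$ be the open subset of the $(a,u)$-plane where $a$, $a+1$, $u$, $1-u$ and $1-u'$ are invertible. Let $W\to V_0$ be the Severi–Brauer scheme of $(a,b)$, and put
$$
v=(a,\,1-u)\in H^2_{et}(W,\mathbb Z/p).
$$
By Tsen's theorem $(a,h)=0$. So at every field-valued point of $W$ we have
$$
v=-(a,\,1-u')=-\iota^*v.\tag{4}
$$

**Lemma 4.1.** *Let $L\supset\kappa$ be a field complete for a discrete valuation $\nu$ which is trivial on $\kappa$. If $y\in W(L)$ does not extend to a point over the valuation ring, then $v(y)=0$.*

*Proof.* If $\nu(u)>0$, then $1-u$ is a $p$-th power and $v(y)=0$. By (4), the same holds if $\nu(u')>0$.

If $\nu(a)\ne0$, then $\nu(uu')>0$, because $\lambda_0$ vanishes at both $0$ and $\infty$. So we are done. If $\nu(a)=0$ and the residue of $a$ lies in $\kappa$, then $a$ is a $p$-th power.

In the remaining case $\nu$ is trivial on $\kappa(a)$. Then $\nu(uu')=0$, and we may assume that $u$ and $u'$ are units. Since $W\to V_0$ is proper and $y$ does not extend, one of $u,u'$ has residue $1$. Say it is $u$. Then $1-u'$ and $1-\lambda_0(a)$ differ by a $p$-th power factor. By (4), $v(y)=-(a,1-\lambda_0(a))$. This class comes from $\operatorname{Br}(\kappa(a))=0$. $\square$

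**Lemma 4.2.** *The class $v$ is non-zero at the generic point of $W$. If $\operatorname{char}\kappa=0$, the exterior power $v^{\times r}$ is non-zero at the generic point of $W^r$, for every $r$.*

*Proof.* The kernel of $\operatorname{Br}(\kappa(V_0))\to\operatorname{Br}(\kappa(W))$ is generated by $\alpha=(a,1-u)+(a,1-u')$, by Amitsur's theorem. Suppose that $(a,1-u)=n\alpha$. The residue along the curve $u=1$ gives $n\equiv1$ modulo $p$. The residue along $u'=1$ gives $n\equiv0$. This proves the first claim.

For the second, choose $\ell\in\{2,3\}$ different from $p$. Extend the $\ell$-adic valuation of $\mathbb Q$ to a valuation $\nu$ of $\kappa$ with value group $\mathbb Q$. Extend it further to a monomial valuation of $\kappa(a_1,u_1,\dots,a_r,u_r)$, as follows. We take the real numbers $1,\nu(a_1),\nu(u_1),\dots,\nu(a_r),\nu(u_r)$ linearly independent over $\mathbb Q$, with $\nu(a_i)$ small and positive and $\nu(u_i)$ close to $-1/2$. Let $L$ be the henselisation and $G$ its value group.

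We have $\nu(u_iu_i')=\nu(a_i)-1$, so $u_i'$ also has negative valuation. Hence $1-u_i\equiv u_i$ and $1-u_i'\equiv u_i'$ modulo $p$-th powers in $L$. So the $i$-th copy of $\alpha$ becomes $(a_i,\lambda_0(a_i))=0$ over $L$. Therefore $\kappa(W^r)$ embeds into a purely transcendental extension of $L$.

It remains to see that the symbol $\{a_1,u_1,\dots,a_r,u_r\}$ is non-zero in $K^M_{2r}(L)/p$. Its image under the valuation map to $\bigwedge^{2r}(G/p)\cong\mathbb Z/p$ is a generator. $\square$

### 4.2 Specialisation

The *tensor ideal* generated by Chow motives $Q_j$ consists of the direct summands of finite sums $\bigoplus Q_j\otimes M_j$, where the $M_j$ are arbitrary Chow motives. Let $O\subset\mathbb C$ be a discrete valuation ring. We say that a motive has *good reduction over $O$* if, up to a Tate twist, it has the form $(Z,\rho)$, where $Z$ comes from a smooth projective $O$-scheme.

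**Theorem 4.3.** *Suppose that $6p$ is invertible in $O$. Let $t_1,\dots,t_r$ be non-zero elements of the maximal ideal of $O$. If $r>1$, suppose that the residue field has characteristic zero. Then $P_{t_1}\otimes\dots\otimes P_{t_r}$ does not belong to the tensor ideal generated by the acyclic motives with good reduction over $O$. In particular, it is non-zero.*

*Proof.* Assume the contrary. Put $X=\prod X_{t_i}$ and $z=z_{t_1}\times\dots\times z_{t_r}$. Then the map defined by $z$ factors through a finite sum of motives $(Z_j,\rho_j)\otimes M_j$, where $(Z_j,\rho_j)$ is acyclic with good reduction. Hence
$$
z=\sum_j(\Theta_j)_*(\rho_j)\quad\text{in }\operatorname{CH}_0(X_{\mathbb C(X)})/p,\tag{5}
$$
for some correspondences $\Theta_j$ from $Z_j\times Z_j$ to $X$, defined over $\mathbb C(X)$. By acyclicity, $\rho_j$ has zero class in $H^*_{et}(Z_j\times Z_j,\mathbb Z/p)$.

*Step 1: models.* All the data in (5) descend from $\mathbb C$ to a finitely generated extension of the fraction field of $O$. Extend the valuation to this field, and enlarge it further. We may then work over the fraction field $K$ of a complete discrete valuation ring $R$ which dominates $O$ and has algebraically closed residue field $\kappa$.

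For $t=t_i$, invert $a$, $a+1$, $a+t$, $u$, $1-u$ and $1-u'$ in $R[a,u]$. Let $\mathcal W_i$ be the Severi–Brauer scheme of $(a,b)$ over this ring. It is smooth over $R$, it carries the involution $\iota$, and its special fibre is $W$.

Birational smooth projective varieties have the same $\operatorname{CH}_0$ over all fields, and the isomorphism is given by a correspondence. So in (5) we may assume that $X_{t_i}$ contains the generic fibre of $\mathcal W_i$. Glue $X_{t_i}$ to $\mathcal W_i$ and compactify. We get a proper flat model of $X_{t_i}$ containing $\mathcal W_i$. The product of these models has a special fibre $X_0$ which contains $W^r$ as an open subset.

The local ring of $\prod_R\mathcal W_i$ at the generic point of $W^r$ is a discrete valuation ring. Its fraction field is $K(X)$ and its residue field is $E=\kappa(W^r)$. Specialise (5) along this ring. Specialisation commutes with proper push-forwards, exterior products and Gysin maps [Fu, §20.3], and the $Z_j$ have smooth models. So we obtain
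$$
\bar z=\sum_j(\bar\Theta_j)_*(\bar\rho_j)\quad\text{in }\operatorname{CH}_0((X_0)_E)/p.\tag{6}
$$
Here $\bar\rho_j$ is a cycle on the smooth projective $\kappa$-variety $\bar Z_j\times\bar Z_j$. Its class modulo $p$ is zero, by smooth and proper base change.

*Step 2: an invariant of zero-cycles.* For a closed point $y$ of $(X_0)_E$, put
$$
\varphi(y)=\begin{cases}\operatorname{Cor}_{E(y)/E}\,v^{\times r}(y)&\text{if }y\in (W^r)_E,\\0&\text{otherwise.}\end{cases}
$$
This is an element of $H^{2r}(E,\mathbb Z/p)$. We claim that $\varphi$ respects rational equivalence. Only curves meeting $(W^r)_E$ matter. On the normalisation of such a curve, Lemma 4.1 shows that $v^{\times r}$ vanishes in the completion at each point outside $W^r$. So the claim is Weil reciprocity on this curve.

*Step 3: $\varphi$ vanishes on the right side of (6).* Fix $j$, and let $\Theta$ be an irreducible component of $\bar\Theta_j$. If its image in $X_0$ misses $W^r$, its contribution is zero.

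Otherwise, apply Gabber's theorem [IT, Theorem 2.1]. It gives an alteration $\Theta'\to\Theta$ of degree prime to $p$, with $\Theta'$ smooth and proper over a finite extension $E'$ of $E$. Consider the pull-backs of $v$ from the $r$ factors to the generic point of $\Theta'$. By Lemma 4.1 they are unramified. By purity for the Brauer group, they extend to classes $\theta_i\in H^2_{et}(\Theta',\mathbb Z/p)$.

If the $i$-th coordinate of a point $y\in\Theta'$ is outside $W$, then $\theta_i(y)=0$. To see this, apply Lemma 4.1 to the valuation given by blowing up $y$. Its residue field is purely transcendental over that of $y$.

Let $q:\Theta'\to\bar Z_j\times\bar Z_j$ be the projection. Up to a factor prime to $p$, the contribution of $\Theta$ is therefore the corestriction from $E'$ to $E$ of the value of $\theta_1\cdots\theta_r$ on the zero-cycle $q^*\bar\rho_j$. This value depends only on the étale class of the zero-cycle, which is zero.

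*Step 4: $\varphi$ does not vanish on the left side of (6).* The generic point of $X$ specialises to that of $W^r$.

For $p=2$, every other term of $\bar z$ has a coordinate which is a $\kappa$-point, and $\varphi$ vanishes on such terms. So $\varphi(\bar z)=v^{\times r}$. For odd $p$, formula (4) gives $\varphi(\bar z)=2^r\,v^{\times r}$. In both cases $\varphi(\bar z)\neq0$ by Lemma 4.2. This is a contradiction. $\square$

### 4.3 Consequences

**Corollary 4.4.** *Let $t$ be transcendental, or a non-zero algebraic number with positive valuation at some prime not dividing $6p$. Then $P_t$ is a non-zero invisible motive. Its $p$-level is one.*

*Proof.* Apply Theorem 4.3 with $r=1$. Take for $O$ the local ring of $\mathbb Q[t]$ at $t=0$ in the first case, and the local ring of the given prime in the second.

A motive of $p$-level $n$ needs a variety of dimension at least $(p^n-1)/(p-1)$ [Vi1, Theorem 2.19]. For $n=2$ over an algebraically closed field, it needs dimension at least $p+2$ [Vi1, Corollary 3.19]. Since $\dim X_t=p+1$, the level is one. $\square$

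**Corollary 4.5.** *Let $p=2$, and let $t$ be as in Corollary 4.4, for example $t=5$. The threefold $X_t$ is unirational, and $\operatorname{CH}^*(X_t)\to H^*(X_t,\mathbb Z)$ is an isomorphism of free abelian groups. Over any algebraically closed field $\Omega$ containing the ground field, its motivic cohomology is*
$$
\operatorname{CH}^*(X_t)\otimes H^{*,*}(\Omega,\mathbb Z).
$$
*But $M(X_t)$ is not a sum of Tate motives.*

*Proof.* Combine Theorem 3.2 and Corollary 4.4. $\square$

By Proposition 2.2(2), a non-zero invisible motive cannot occur in smaller dimension.

Choose a transcendence basis $(t_i)$ of $\mathbb C$ over $\mathbb Q$. For a finite non-empty set $I$ of indices, put $P_I=\bigotimes_{i\in I}P_{t_i}$.

**Theorem 4.6.** *Fix a prime $p$.*

1. *Let $\mathcal J$ be any family of finite non-empty sets of indices. Then $P_I$ belongs to the tensor ideal generated by the motives $P_J$, $J\in\mathcal J$, if and only if $J\subset I$ for some $J\in\mathcal J$.*
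2. *Invisible motives of $p$-level one generate $2^{2^{\aleph_0}}$ different tensor ideals of complex Chow motives.*
3. *The ideal of acyclic $p$-primary motives over $\mathbb C$ is not generated by fewer than $2^{\aleph_0}$ objects. Over $\overline{\mathbb Q}$ it is not finitely generated.*

*Proof.* (1) The condition is clearly sufficient. If it fails, every $P_J$ has a factor $P_{t_j}$ with $j\notin I$. These factors are defined over the algebraic closure $k_0$ of $\mathbb Q(t_j:j\notin I)$. Let $O\subset k_0(t_i:i\in I)$ be the valuation ring of the order of vanishing at the origin. All motives defined over $k_0$ have good reduction over $O$, so Theorem 4.3 applies.

(2) By (1), different subsets of $\{P_{t_i}\}$ generate different ideals. There cannot be more ideals, as there are only $2^{\aleph_0}$ isomorphism classes of complex Chow motives.

(3) Fewer than $2^{\aleph_0}$ motives are defined over a common algebraically closed subfield $k_0\ne\mathbb C$. If they are acyclic, Theorem 4.3 shows that they do not generate $P_t$ for any $t\notin k_0$. Finitely many acyclic motives over $\overline{\mathbb Q}$ have good reduction at almost all primes. So they do not generate $P_\ell$ when $\ell$ is a large prime number. $\square$

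**Remark 4.7.** Let $P_t$ be as in Corollary 4.4. Chow groups are obtained from the algebraic cobordism of Levine–Morel by dividing out the augmentation ideal of the Lazard ring. By the graded Nakayama lemma, the cobordism lift of $P_t$ has zero cobordism groups over every algebraically closed field. Hence its $K_0$ and its algebraic Morava K-theories vanish there as well. On the other hand, $P_t$ has level one, so all its Morava motives $P_t^{K(n)}$ with $n\ge1$ are non-zero [Vi1, Proposition 2.13]. $\triangle$
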